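# Hopcroft's Problem Below $n^{4/3}$: Inference, Cross-Ratios, and Decision Trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n$ points and $n$ hyperplanes in $\mathbb R^d$, Hopcroft's problem asks for the number of incident pairs, or of point-above-hyperplane pairs. Chan and Zheng solved it in $O(n^{2d/(d+1)})$ time, a bound conjectured to be optimal. We show that it is not optimal in any dimension. For arbitrary real input, we give deterministic algorithms running in $O(n^{4/3}/(\log\log n)^{1/9})$ time in the plane, and in $n^{2d/(d+1)}/\log^{\Omega(1)}n$ time for every constant $d\ge3$.

Both algorithms come from shallower algebraic decision trees. For $d\ge3$ the depth drops by a polynomial factor, and in the plane it drops to $O(n^{4/3}/\log^{1/9}n)$.

## 1 Introduction

Around 1980, Hopcroft asked how quickly one can detect an incidence among $n$ points and $n$ lines. The problem became the standard test case for offline nonorthogonal range searching. Work in the following decade led to Chazelle's $O(n^{4/3}\log^{1/3}n)$ bound [7] and Matoušek's $n^{4/3}2^{O(\log^*n)}$ bound [17]. Chan and Zheng [5] removed the last extra factor, obtaining $O(n^{4/3})$ time in the plane and $O(n^{2d/(d+1)})$ time in $\mathbb R^d$.

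There were good reasons to stop there. Erickson [12] proved an $\Omega(n^{4/3})$ lower bound for partitioning algorithms, and Chazelle [6] proved related bounds in the semigroup model. Recent papers reach $O(n^{4/3})$ for further problems and treat it as the likely limit [20, 21]. As far as we know, the subquadratic 3SUM algorithm of Alman and Vassilevska Williams [1] has not changed this.

**Main new result.** We solve Hopcroft's problem in $o(n^{2d/(d+1)})$ time in every constant dimension $d\ge2$. As in [5], the algorithms are deterministic, run on the real RAM, and count both incidences and point-above-hyperplane pairs. Let
$$\sigma=\frac{2d}{d+1},\qquad \varepsilon_d=\frac{(d-1)(d-2)}{(d+1)(d^3-d^2-1)}.$$

| | $d=2$ | $d\ge3$ |
|---|---|---|
| Previous time and depth [5] | $n^{4/3}$ | $n^\sigma$ |
| Randomized depth | $n^{4/3}/\log^{1/9}n$ | $n^{\sigma-\varepsilon_d}\log^3n$ |
| Deterministic depth | $n^{4/3}/\log^{1/9}n$ | $n^{\sigma-\varepsilon_d/20}\log^3n$ |
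| Deterministic time | $n^{4/3}/(\log\log n)^{1/9}$ | $n^\sigma/\log^{\Omega(1)}n$ |

For $d=3$, the randomized exponent is $25/17$ instead of $3/2$.

**Significance.** The savings in time are small and the algorithms are impractical. Their interest is that the known lower bounds fail for general algorithms, and even for decision trees whose tests involve $O(1)$ input numbers. Chan and Zheng asked whether the decision tree complexity is near linear. We make progress on that question but do not settle it.

**Difficulty of going below $n^{4/3}$.** Cuttings leave about $n^{4/3}$ pairs that look as if they must be tested one by one. Kane, Lovett, and Moran [16] avoid such tests for 3SUM by *inferring* most answers from a random sample. Their method relies on linear dependencies among the tests, whereas our tests are linearly independent quadratic polynomials. Earlier improvements for nonlinear problems, such as [2], exploit a product structure that we do not have. Moreover, the tested values may span arbitrarily many orders of magnitude, so rounding the input does not help.

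**First approach via elimination.** For $d\ge3$, two points and $d-1$ hyperplanes satisfy an identity whose ingredients can be approximated cheaply in bulk. Its largest term can then be inferred from the others. An extremal graph bound limits how many pairs escape this rule. The combination of that bound with cuttings follows Clarkson et al. [8].

**Second approach via cross-ratios.** In the plane, an incidence forces certain cross-ratios to equal 1. After taking logarithms, these conditions become linear with constant coefficients. Counting over $\Theta(\log n)$ levels of a cutting shows that the conditions overlap heavily, and a rank bound then shows that some follow from others.

Several earlier ideas are related. Solymosi [19] found triangles in dense incidence configurations, and Currier, Solymosi, and Yu [9] proved that extremal configurations are largely rigid. Fomin and Pylyavskyy [13] derive incidence theorems by multiplying cross-ratios. Our rank bound is in the spirit of those for design matrices [3, 10].

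## 2 Preliminaries

Let $h(p,\ell)$ be the signed vertical distance from the hyperplane $\ell$ up to the point $p$. We regard pairs $(p,\ell)$ as edges of a bipartite graph. We assume that $n$ is large and ignore the rounding of parameters.

A *comparison* tests the sign of a constant-degree polynomial in $O(1)$ input numbers, taken from a fixed family $\Gamma$ of size $n^{O(1)}$. By the Milnor–Thom bound, $\Gamma$ has $n^{O(n)}$ sign patterns. A pair is *resolved* if the comparisons made so far determine the sign of $h$. Until Section 6 we count only comparisons, and the goal is to resolve all pairs. Randomized algorithms never err.

We assume general position, by symbolic perturbation [11]. Add $\delta^2j^i$ to the $i$-th parameter of the $j$-th point and of the $j$-th hyperplane, and lower all points by $\delta$, where $\delta>0$ is infinitesimal. This preserves the strictly-above pairs and multiplies the cost by a constant. Raising the points instead counts the incidences as well.

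**Lemma 2.1** (Hierarchical Cutting Lemma [7]). *There is a constant $\rho>1$ with the following property. Given $n$ hyperplanes and $r\le n$, in $O(nr^{d-1})$ time we can build nested decompositions of $\mathbb R^d$, one for each level $r'=1,\rho,\rho^2,\dots$ up to $r$. Level $r'$ has $O(r'^d)$ convex cells of constant complexity, each crossed by at most $n/r'$ hyperplanes and each with $O(1)$ children.*

In the plane this construction needs only comparisons in our sense. In higher dimensions the same holds for a single cutting with $r\le n^{1-\Omega(1)}$ [18]; see [5, §4.3].

Given $m$ points, a *cutting step* splits them into $O(r^d)$ groups of size at most $m/r^d$, each with at most $n/r$ unresolved hyperplanes. It costs $O(nr^{d-1}+m\log r)$. A cutting step followed by a dual one gives, for $b\le n$,
$$T(n)\le O\big((n/b)^\sigma\big)\,\big(T(b)+b\log n\big).\tag{1}$$

The next lemma collects two results of Chan and Zheng. Part (a) extends a technique of Fredman [14].

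**Lemma 2.2** ([5, §7 and §5.1]).

(a) *Any adaptive sequence of $M$ root-to-leaf searches in bounded-degree trees, where membership in a node is decided by $O(1)$ comparisons, can be done with $O(M+n\log n)$ comparisons in total.*

(b) *All pairs among $m\le n$ points and $m'\le n$ lines can be resolved with $O((mm')^{2/3}+(m+m')\log n)$ comparisons.*

**Lemma 2.3** (Kane, Lovett, and Moran [16]). *Let $H\subset\mathbb Z^N$ have entries bounded by $w$ in absolute value. For an unknown $z\in\mathbb R^N$, the signs of all $\langle v,z\rangle$ with $v\in H$ can be found with $O(N\log(Nw)\log|H|)$ sign queries. Each query has the form $\langle v,z\rangle$ or $\langle v-v',z\rangle$ with $v,v'\in H$.*

We also use Janson's inequality [15]. Choose elements independently at random, and let $X$ count the fully chosen sets in a given family. Suppose that, conditioned on any one set being chosen, the expected number of chosen sets meeting it is at most $\Delta$. Then $\Pr[X\le \mathbb EX/2]\le e^{-\mathbb EX/(8\Delta)}$.

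## 3 Inference from Approximate Values

Put $\eta=n^{-100}$ and $\Lambda=2^{n^3}$. Let $\mathbf x$ be the actual input and $\mathbf y$ another input. A function of the input is *stable* if its two values have the same sign and one of the following holds:

- their ratio is within $1\pm\eta$;
- both have absolute value at least $\Lambda$;
- both have absolute value at most $1/\Lambda$.

Let $\mathcal Q$ be a list of rational functions, each of constant degree in $O(1)$ input numbers, drawn from a fixed polynomial-size family. A *$\mathcal Q$-term* is a product of at most 20 factors. Each factor is a member of $\mathcal Q$, a difference of two members, or the reciprocal of a nonzero such quantity.

**Lemma 3.1** (Sketch Lemma). *If $|\mathcal Q|=N\le n^3$, then after $O(N\log^2n)$ comparisons, all $\mathcal Q$-terms are stable for every $\mathbf y$ consistent with the answers.*

*Proof.* Sort $\mathcal Q\cup\{0\}$, and let $g_1,g_2,\dots$ be the nonzero gaps between consecutive values. Apply Lemma 2.3 to the vector consisting of the $\log g_i$ and $\log(1+\eta^2)$. Use all forms
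$$\textstyle\sum\pm\log g_i-j\log(1+\eta^2)$$
with at most 20 gaps and $|j|\le n^{204}$. After exponentiating and clearing denominators, each query is a comparison.

Every product of at most 20 gaps and reciprocals of gaps is now known within a factor $1+\eta^2$, or known to lie outside $[\Lambda^{-2},\Lambda^2]$. Up to sign, a nonzero member or difference is a sum of gaps. It equals its largest summand times a number in $[1,N]$, and that number is known within a factor $1+O(N\eta^2)$. The lemma follows. ∎

**Lemma 3.2** (Dominance Lemma). *Let $f_1,\dots,f_M$, with $M\le n^3$, have the same nonzero signs at $\mathbf x$ and $\mathbf y$, and let all ratios $f_i/f_j$ be stable. Suppose that at both inputs*
$$g=\sum_i c_i(1+\theta_i)f_i,$$
*where the $c_i$ are constants with $2^{-n^2}\le|c_i|\le2^{n^2}$, and the $\theta_i$ may depend on the input but satisfy $|\theta_i|\le\theta\le1$. If*
$$\sum_i|c_if_i(\mathbf x)|<\frac{|g(\mathbf x)|}{10(\theta+\eta)},$$
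*then $g$ has the same sign at both inputs.*

*Proof.* Say $|c_1f_1(\mathbf x)|$ is largest, and put $\kappa=f_1(\mathbf y)/f_1(\mathbf x)>0$. Then $|f_i/f_1|<\Lambda$ at $\mathbf x$ for all $i$. So either $f_i(\mathbf y)/\kappa=(1\pm\eta)f_i(\mathbf x)$, or $|c_if_i|\le2^{2n^2}|c_1f_1|/\Lambda$ at both inputs. Hence
$$|g(\mathbf y)/\kappa-g(\mathbf x)|\le3(\theta+\eta)\sum_i|c_if_i(\mathbf x)|<|g(\mathbf x)|.\qquad∎$$

Fix a base list, and for a set $S$ of pairs let $\mathcal Q(S)$ consist of the base list and the values $h(e)$, $e\in S$. A pair $e$ is *inferred from $S$* if $h(e)$ keeps its sign at every $\mathbf y$ for which all $\mathcal Q(S)$-terms are stable. Sketching $\mathcal Q(S)$ resolves all such pairs.

The next lemma is the symmetrization argument of [16]. It holds for any notion of inference that is monotone in $S$.

**Lemma 3.3** (Sampling Lemma). *Suppose that every $T\subseteq E$ with $|T|>Z$ has an element inferred from the rest of $T$. Let $S$ contain each element of $E$ independently with probability $\phi$. Then the expected number of elements of $E$ not inferred from $S$ is at most $Z/\phi$.*

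*Proof.* The elements $e\in S$ not inferred from $S-e$ form a set in which no element is inferred from the rest. So there are at most $Z$ of them. Their expected number is $\phi\sum_{e\in E}\Pr[e\text{ is not inferred from }S-e]$. ∎

In particular, taking $\phi=\min(1,2Z/|E|)$ halves $E$ in expectation, using a sample of expected size at most $2Z$.

## 4 First Approach via Elimination

Let $d\ge3$. We begin with an unbalanced case.

**Lemma 4.1.** *Let $m=\lambda^{(d-1)^2}$ and $M=\lambda^{d^2-2}$, both at most $n$. All pairs among $m$ points and $M$ hyperplanes can be resolved with $O(m^2\log^3n)$ expected comparisons.*

*Proof.* Put $r=\lambda^{d-1}$ and $g=\lambda^{d-2}$, so that $r^dg^{d-1}=m^2$. A dual cutting step with parameter $r$ costs $O(m^2\log n)$. It leaves $O(r^d)$ subproblems, each with at most $g$ hyperplanes and at most $g^{d-1}$ points.

Take two points $p,q$ and $d-1$ hyperplanes $\ell_1,\dots,\ell_{d-1}$ of one subproblem. Let $\ell_j$ have slopes $a_{j,1},\dots,a_{j,d-1}$. Let $\beta_1,\dots,\beta_{d-1}$ be the signed maximal minors of the $(d-2)\times(d-1)$ matrix with columns $(1,a_{j,3},\dots,a_{j,d-1})$. Then $\sum_j\beta_j=0$, and $\sum_j\beta_ja_{j,i}=0$ for $i\ge3$. With $u=p-q$ and $v_i=\sum_j\beta_ja_{j,i}$, we obtain
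$$\sum_j\beta_j\big(h(q,\ell_j)-h(p,\ell_j)\big)=u_1v_1+u_2v_2=u_1v_2\Big(\frac{u_2}{u_1}+\frac{v_1}{v_2}\Big).\tag{2}$$
The perturbation makes $\beta_j,u_1,v_2$ nonzero, since their leading coefficients in $\delta$ are generalized Vandermonde determinants.

The base list contains $u_1$ and $u_2/u_1$ for all pairs of points. It also contains the $\beta_j$, $v_2$, and $-v_1/v_2$ for all $(d-1)$-tuples of hyperplanes within a subproblem. Its size is $O(m^2+r^dg^{d-1})=O(m^2)$, and the right side of (2) is a term over this list.

Solve (2) for the summand $\beta_jh$ of largest absolute value. The remaining terms have total absolute value at most $4d$ times as large. By the Dominance Lemma, the corresponding edge is inferred from the other edges of this $K_{2,d-1}$.

If a set of edges in a subproblem contains no such $K_{2,d-1}$, then $\sum_p\binom{\deg p}{d-1}\le\binom g{d-1}$. Since $\deg p\le d-2+\binom{\deg p}{d-1}$, the set has $O(g^{d-1})$ edges. Summing over the subproblems, the Sampling Lemma applies with $Z=O(m^2)$. So $O(\log n)$ expected rounds suffice, each costing $O(m^2\log^2n)$ in expectation. ∎

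**Theorem 4.2.** *For constant $d\ge3$, all pairs among $n$ points and $n$ hyperplanes can be resolved with $O(n^{\sigma-\varepsilon_d}\log^3n)$ expected comparisons.*

*Proof.* Let $\lambda=n^{(d-1)/(d^3-d^2-1)}$ and $r=\lambda^{(2d-3)/(d-1)}$. Then $n/r^d=m$ and $n/r=M$, with $m,M$ as in Lemma 4.1. Apply a cutting step with parameter $r$, which costs $O(nm)$, and then apply the lemma to each group. The total cost is $O(r^dm^2\log^3n)=O(nm\log^3n)$, and
$$\log_n(nm)=1+\frac{(d-1)^3}{d^3-d^2-1}=\sigma-\varepsilon_d.\qquad∎$$

## 5 Second Approach via Cross-Ratios

Now let $d=2$. Write $x_p$ for the abscissa of a point and $a_\ell$ for the slope of a line. These $2n$ numbers form the base list. Set
$$k=n^{1/3},\qquad K=c\log^{1/8}n,\qquad Z=k^4/K,\qquad \theta=n^{-20},$$
where $c>0$ is a small constant. Let $R=\Theta(n^{1/1000})$ be a power of $\rho$.

### 5.1 Preparation

Apply a cutting step with $r=k/K$, and then a dual step with the same $r$ in each group. Use Lemma 2.2(a) for point location. This costs $O(nr)=O(Z)$ and leaves a set $E$ of $O(n^2/r^2)=O(K^3Z)$ unresolved pairs.

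Clip the cells of the primal hierarchy to a bounding box of the points. Call the cells of level $R$ *fine*, and let $V$ be the set of their $O(R^2)$ vertices. Split the points of each fine cell into *fine groups* of size at most $n/R^2$. There are $O(R^2)$ fine groups in all.

With $O(Z)$ more comparisons we can ensure the following.

- **(E1)** If $(p,\ell)\in E$, then $\ell$ crosses the cell of $p$ at every level.
- **(E2)** If $(p,\ell)\in E$, then $\ell$ meets the face containing $p$ in the arrangement of all lines spanned by $V$.
- **(E3)** Each line has at most $K^4k/R$ edges of $E$ into each fine group.

Pairs violating (E1) are resolved by the cutting. Pairs violating (E2) are resolved by brute force, at cost $O(nR^8)$. For (E3), only $O(nR/K^2)$ combinations of a line and a fine group exceed the limit. Resolve each group against its offending lines by Lemma 2.2(b). By concavity, this costs
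$$O\Big(R^2\Big(\frac n{R^2}\cdot\frac n{RK^2}\Big)^{2/3}+nR\log n\Big)=O(Z).$$

### 5.2 Paths and hard sets

A *path* $s\,\ell\,p\,t$ consists of points $s\ne p$, lines $\ell\ne t$, and the edges $(s,\ell),(p,\ell),(p,t)$. Its *center* is $(p,\ell)$. Its *entry* is the pair $(s,t)$, with *row* $s$ and *column* $t$. Its *area* is $\alpha=(x_s-x_p)(a_\ell-a_t)$. Direct expansion gives
$$h(s,t)=\alpha+h(s,\ell)-h(p,\ell)+h(p,t).\tag{3}$$

The path is *thin* if $|h|\le\theta|\alpha|$ on its three edges. A set of edges is *hard* if it has no 4-cycle and every path on one of its 6-cycles is thin.

**Lemma 5.1.** *The set $E$ can be resolved with $O(K^3Z)$ expected comparisons, by a procedure whose expected cost is only $O(Z\log K)$ if $E$ has no hard subset of size $Z$.*

*Proof.* The Sketch Lemma is too expensive for a sample $S$ of size $Z$, so we use a weaker sketch. Sketch the base list once. By the proof of Lemma 3.1, we then know the order of the $O(n^2)$ products of two gaps, and their ratios to precision $1+\eta^2$ up to size $\Lambda^2$.

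Find the sign of each $h(e)$, $e\in S$, and insert $|h(e)|$ into this sorted list. Then find the ratios to its two neighbors, with the same precision and range. These are $O(|S|)$ searches, so Lemma 2.2(a) applies. The ratio of any two values in the list is a product of $O(n^2)$ consecutive ratios, and every area is, up to sign, a sum of $O(n^2)$ products of gaps. Hence all ratios among areas and sampled values are stable.

This information suffices to infer an edge of any set that is not hard, given the other edges.

- On a 4-cycle, (3) relates the four values of $h$ to one area.
- On a 6-cycle, two applications of (3) to the same entry relate the six values to two areas. If one of the two paths is not thin, both areas are $O(\max|h|/\theta)$.

In either case, the Dominance Lemma infers the edge with the largest $|h|$.

Run $O(\log K)$ rounds with $\phi=\min(1,2Z/|E|)$, and then test the remaining pairs directly. If there is no hard subset of size $Z$, the Sampling Lemma leaves $O(Z)$ pairs in expectation. ∎

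It remains to destroy large hard sets. Sections 5.3–5.6 prove the following.

**Lemma 5.2** (Main Lemma). *Let $E$ satisfy (E1)–(E3). There is a random set $S\subseteq E$ of expected size $O(|E|/R)$, with distribution depending only on $E$, such that the following holds. If $E$ contains a hard set $F$ of size $Z$, then in expectation $\Omega(Z)$ edges of $F$ are inferred from $S$.*

Fix $F$. All paths and adjacencies below refer to $F$. Since $F$ has no 4-cycle, two distinct paths with the same entry have vertex-disjoint centers. They therefore form a 6-cycle, and both are thin.

### 5.3 Finding many minors

A *minor* $\mu$ consists of a center $e=(p,\ell)$, two rows $s_1,s_2\ne p$ adjacent to $\ell$, and two columns $t_1,t_2\ne\ell$ adjacent to $p$. It has five edges, four paths, and four entries. We identify it with the linear form
$$\mu(z)=z_{s_1t_1}+z_{s_2t_2}-z_{s_1t_2}-z_{s_2t_1}$$
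in variables indexed by all point–line pairs. Thus $\mu(\log|h|)$ is the logarithm of a cross-ratio, and it vanishes if the five edges are incidences.

Among three edges $(p_i,\ell)$ on one line, say that the first *dominates* if $|h(p_1,\ell)(x_{p_2}-x_{p_3})|$ is largest among the three analogous products. Define domination among three edges at one point in the same way, using slopes. A minor is *central* if its center dominates both of its triples.

Call an entry $(s,t)$ *near* if $t$ crosses the fine cell of $s$. The set $\mathcal N$ of near entries has size at most $n^2/R$.

**Lemma 5.3.** *There are $L=\Theta(\log n)$, $q=\Theta(k^2/(K^7R))$, and a family $\mathcal M$ of $\Omega(LZq^2)$ central minors such that:*

1. *all their entries are near and all their paths are thin;*
2. *they use at most $LZq$ paths, and each path lies in at most $q$ of them;*
3. *each edge is the center of at most $Lq^2$ of them, and these use at most $k$ rows and $k$ columns.*

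*Moreover, $|\mathcal N|q\le|\mathcal M|/12$.*

*Proof.* We first order the edges at each point $p$. Let $t$ be adjacent to $p$. By (E2), $t$ passes through a point in the same face as $p$. Moving that point to $p$ inside the face does not change the order in which a line rotating about it meets $V$. So some line $t^*$ through $p$ has the same sign pattern on $V$ as $t$. Order the edges at $p$ by the direction of $t^*$. The lines crossing any given fine cell then form $O(1)$ intervals in this order.

Choose $L=\Theta(\log R)$ levels $r\le R$, called *scales*, with consecutive ones a large constant factor apart. For a scale $r$, put
$$q_1=\frac{c_1k}{Kr},\qquad q_2=\frac{c_2kr}{K^6R},\qquad q=q_1q_2,$$
where $c_2\ll c_1\ll1$ are constants. Note that $q$ does not depend on $r$.

Within each cell of level $r$, merge the fine groups into *coarse groups* of at most $(R/r)^2$ fine groups each. We need only $O(r^2)$ coarse groups in total, and by (E1) each is adjacent to at most $n/r$ lines.

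Split the edges between each line and each coarse group into *row classes* of size $q_1$. Split the edges at each point into *column classes* of $q_2$ consecutive edges. At most $O(nrq_1)+nq_2\le Z/50$ edges are left over. A path or minor *has scale $r$* if all its other edges lie in the two classes of its center.

Every triple has a dominating edge. So among any $q_1/10$ edges of a row class, one dominates at least $q_1^2/1000$ triples. Hence nine tenths of the edges in the class do so, and likewise for column classes. This gives $\Omega(Zq^2)$ central minors of scale $r$, with an absolute implied constant. We now delete three kinds of minors.

*(i) Minors with an entry that is not near.* Consider a center $(p,\ell)$ and an edge $(s,\ell)$ in its row class. By (E1), $\ell$ crosses the fine cell of $s$. So does every line in the column class of $(p,\ell)$, unless that class contains an endpoint of one of the $O(1)$ intervals for this cell. For fixed $p$ there are at most $(R/r)^2$ fine groups to consider. By (E3), the number of exceptional triples $(p,\ell,s)$ is therefore at most
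$$n\cdot(R/r)^2\cdot O(q_2)\cdot K^4k/R=O(c_2/c_1)\,Zq_1.$$
They lie in $O(c_2/c_1)Zq^2$ minors, a small fraction.

*(ii) Minors containing a path with two scales.* For $r<r'$, at most $Zq_1(r')q_2(r)=Zq\,r/r'$ paths have both scales. Each path lies in at most $q$ minors of a given scale. Since the scales are widely spaced, we again lose a small fraction. Afterwards each path lies in at most $q$ minors altogether.

*(iii) Minors containing a path that is the only path with its entry.* There are at most $|\mathcal N|q$ of these over all scales together. Now
$$|\mathcal N|q\le k^6q/R=O(K^8Zq^2)=O(c^8)\,LZq^2,$$
which is a small fraction of the total when $c$ is small. This also proves the last assertion of the lemma.

Every remaining path shares its entry with another path, so it is thin. The other bounds follow from the class sizes. ∎

From now on, all minors come from $\mathcal M$. The *block* of an edge $e$ is the set of entries of the minors centered at $e$. Since $F$ has no 4-cycle, *two blocks share at most one entry, and if they share one, their centers are vertex-disjoint.*

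We next estimate $\mu(\log|h|)$. Put
$$X_i=x_{s_i}-x_p,\quad A_j=a_\ell-a_{t_j},\quad h_0=h(e),\quad h_i=h(s_i,\ell),\quad h'_j=h(p,t_j).$$
By (3), $h(s_i,t_j)=X_iA_j+h_i+h_j'-h_0$. The determinant of this $2\times2$ matrix is
$$\begin{aligned}&-h_0(X_1-X_2)(A_1-A_2)+(X_1h_2-X_2h_1)(A_1-A_2)\\&\qquad+(A_1h_2'-A_2h_1')(X_1-X_2)-(h_1-h_2)(h_1'-h_2').\end{aligned}$$
Divide it by $X_1X_2A_1A_2$ and call the result $\Sigma_\mu$. Keeping $X_1-X_2$ and $A_1-A_2$ as single factors, $\Sigma_\mu$ is a sum of nine terms with at most seven factors each.

Only the first term involves $h_0$. Call it the *main term*, and let $\operatorname{size}(\mu)$ be its absolute value at $\mathbf x$. It is the largest of the nine terms at $\mathbf x$. For the four terms linear in the $h_i$ or $h_j'$, this is centrality. For the other four, centrality and thinness give
$$|h_ih_j'|\le|h_0(X_1-X_2)(A_1-A_2)|\cdot\frac{|h_0|}{|X_{3-i}A_{3-j}|}\le\theta\,|h_0(X_1-X_2)(A_1-A_2)|.$$

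At any input where $h(s_i,t_j)=(1+O(\theta))X_iA_j$ for all $i,j$, the cross-ratio is $1+O(\theta)$. Consequently
$$\mu(\log|h|)=(1+O(\theta))\,\Sigma_\mu.\tag{4}$$

### 5.4 Ordering minors by size

We want to express a minor through minors that are not much larger. For $\tau\ge0$, let $U_\tau$ be the largest subset of $\mathcal N$ with the following property: each $u\in U_\tau$ has four blocks, in each of which it belongs to at least $q/R$ minors that have size at most $\tau$ and all entries in $U_\tau$.

These sets grow with $\tau$. Let $\tau(u)$ be the least $\tau$ with $u\in U_\tau$, or $\infty$ if there is none. If $\tau(u)$ is finite, *designate* four such blocks for $u$ at threshold $\tau(u)$. A minor is *late* if its size is at least $\tau(u)$ for each of its entries $u$.

**Lemma 5.4.** *There are $\Omega(Z)$ edges, called* targets, *each of which is the center of at least $k^4/R^3$ late minors.*

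*Proof.* Start from $\mathcal N$ and lower $\tau$ through all the sizes, removing entries one at a time when they violate the property. When $u$ is removed, all but three of its blocks have fewer than $q/R$ minors that contain $u$, have size below $\tau(u)$, and have lost no entry yet.

Charge each minor that is not late to its first removed entry. That entry $u$ has the largest $\tau(u)$, so the minor has size below $\tau(u)$. By Lemma 5.3, the total charge is at most
$$3|\mathcal N|q+LZq\cdot q/R\le|\mathcal M|/2.$$
So $\Omega(LZq^2)$ minors are late. Each edge is the center of at most $Lq^2$ minors, so $\Omega(Z)$ edges are centers of $\Omega(Lq^2)\ge k^4/R^3$ late ones. ∎

### 5.5 Sampling and local decoding

Let $C=R^{20}$. We draw three independent *layers*. In each layer, every point and line becomes a *seed* with probability $C/k$, and every edge of $E$ is *marked* with probability $1/R$. Let $S_0$ consist of the marked edges and the edges of $E$ incident to a seed. Let $S_1$ be an independent sample of $E$ with rate $1/R$. The set in the Main Lemma is $S=S_0\cup S_1$.

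A minor is *known* if its center is marked and its rows and columns are seeds. Its five edges then lie in $S_0$. An entry $u$ is *live* if $\tau(u)<\infty$, its row and column are seeds, and one of its designated blocks has a marked center.

Here "w.h.p." means with probability $1-n^{-\gamma}$ for an arbitrarily large constant $\gamma$, so union bounds over polynomially many events are allowed. We use two facts.

- W.h.p. each block has $O(C)$ seed rows and $O(C)$ seed columns. In particular, there are $O(ZC^2)$ live entries.
- Among any fixed $O(C^8)$ vertices, w.h.p. only $O(1)$ are seeds of a given layer, because $C^9/k\le n^{-0.1}$.

**Lemma 5.5.** *W.h.p., every live entry $u$ satisfies an identity of linear forms*
$$z_u=\sum_wP_{uw}z_w+\sum_\nu c_{u\nu}\,\nu(z).$$
*Here $w$ ranges over live entries with $\tau(w)\le\tau(u)$, and $\nu$ ranges over known minors of size at most $\tau(u)$. Moreover, $\sum_\nu|c_{u\nu}|\le13$ and $\sum_wP_{uw}^2=O(R^{-42})$.*

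*Proof.* Before sampling, fix an entry $u_0$ and one of its designated blocks $e_0$. We construct w.h.p. an identity that has the required form whenever $e_0$ is marked and the row and column of $u_0$ are seeds. A union bound then completes the proof.

*The expansion.* A minor $\nu$ containing an entry $u$ expresses $z_u$ as a signed sum of $\nu(z)$ and three other variables. We apply this rule in three steps, starting from $(u_0,e_0)$. Step $j$ uses layer $j$.

To expand $u$ in a designated block $e$, take the at least $q/R\ge k^2/R^3$ minors supplied by the definition of $U_{\tau(u)}$. Each has one *new row* and one *new column*, besides those of $u$. For every other entry $w$ of these minors, fix a *next block* that is designated for $w$ and differs from $e$. In step 2, we also require its center to be vertex-disjoint from $e_0$. This is possible because the four designated centers of $w$ are pairwise disjoint. Distinct entries of $e$ get distinct next blocks.

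A minor *survives* if, in layer $j$, its new row and new column are seeds and its three next blocks are marked. The expected number of survivors is at least $C^2/R^6$. Two survival events are dependent only if the minors share a new row or a new column. Janson's inequality with $\Delta=O(C)$ therefore gives at least $C^2/(2R^6)$ survivors w.h.p.

In steps 2 and 3 we discard some survivors. Consider the centers of all blocks being expanded in the current step. Discard a minor if its new row is adjacent to two distinct lines of these centers, or if its new column is adjacent to two distinct points of these centers. There are $O(C^4)$ centers, and hence $O(C^8)$ such rows and columns, all determined before layer $j$ is drawn. W.h.p. only $O(1)$ of them are seeds of that layer, so each expansion loses $O(C)$ minors.

Average the rule over the remaining minors, and continue with each resulting entry in its next block. An entry other than $u$ occurs in $O(C)$ of these minors. Its coefficient in this average thus has absolute value at most $\omega=O(R^6/C)=O(R^{-14})$.

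After three steps, all minors used are known and all resulting entries are live. The value of $\tau$ never increases along the way. The absolute coefficients sum to at most $1+3+9=13$ on the minors and at most $27$ on the entries. It remains to show that each entry has coefficient $O(\omega^3)$.

*Few collisions.* In steps 2 and 3, each entry is produced from at most two blocks. Indeed, it has a new row or a new column. A new row determines the line of the center, by the discarding rule. That line and the entry's column then determine the point of the center, as $F$ has no 4-cycle. The case of a new column is symmetric.

Each block $e_1$ expanded in step 2 is reached through a single entry of $e_0$, with absolute weight at most $\omega$. Now fix any block $e_2$ whose center is disjoint from $e_0$. It shares $O(C^2)$ entries in total with the blocks $e_1\ne e_2$. W.h.p. only $O(1)$ of the rows and columns of these entries are seeds of layer 2.

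Suppose that step 2 produces an entry whose next block is $e_2$. Its row is either one of these $O(1)$ seeds, or is inherited from an entry of $e_0$. In the latter case it is the unique common neighbor of the lines of $e_0$ and $e_2$. The same holds for its column. So there are $O(1)$ such entries, and $e_2$ is reached with total absolute weight $O(\omega^2)$.

Step 3 therefore gives each entry a coefficient $O(\omega^3)$. Hence $\sum_wP_{uw}^2\le27\cdot O(\omega^3)=O(R^{-42})$. ∎

Summing over the live entries, we obtain
$$D:=\sum_{u,w}P_{uw}^2=O(ZC^2R^{-42})=O(Z/R^2).$$

Also, *w.h.p. every target $e$ is the center of a late minor $\mu_e$ whose four entries are live.* To see this, fix for each entry a designated block other than $e$. Count the late minors at $e$ for which, in layer 1, both rows and both columns are seeds and these four blocks are marked. The expected count is at least $C^4/R^7$, and Janson's inequality applies with $\Delta=O(C^3)$.

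### 5.6 Inferring a target

Condition on an outcome of the three layers for which all the preceding events hold.

**Lemma 5.6.** *In any set $T$ of more than $4D$ targets outside $S_0$, some $e$ is inferred from $S_0\cup(T-e)$.*

*Proof.* Define the *cost* of a combination $\sum c_\nu\nu$ of minors to be $\sum|c_\nu|\operatorname{size}(\nu)$. We first find a dependency of small cost.

For live $u$, put $\tilde z_u=z_u/\tau(u)$. Lemma 5.5 becomes
$$\tilde z=\tilde P\tilde z+\xi,\qquad \tilde P_{uw}=P_{uw}\,\tau(w)/\tau(u),$$
where each $\xi_u$ is a combination of known minors of cost at most 13. Since $\tau(w)\le\tau(u)$ whenever $P_{uw}\ne0$, the squared Frobenius norm of $\tilde P$ is at most $D$. Its singular value decomposition gives $\tilde P=B+B'$ with $\operatorname{rank}B\le4D$ and $\|B'\|\le1/2$. Thus
$$\tilde z=(I-B')^{-1}(B\tilde z+\xi).$$

Because $\mu_e$ is late, the form $\mu_e/\operatorname{size}(\mu_e)$ has four coefficients of absolute value at most 1 in the variables $\tilde z$. So
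$$\mu_e/\operatorname{size}(\mu_e)=\langle v_e,B\tilde z\rangle+\langle v_e,\xi\rangle\qquad\text{with }\|v_e\|_2\le4.$$
The vectors $B^{\mathsf T}v_e$, $e\in T$, are linearly dependent. Take a dependency, and let $e$ have the largest coefficient in absolute value. Solving for $\mu_e$ gives
$$\mu_e=\sum_\nu c_\nu\nu,\qquad\text{of cost at most }n^4\operatorname{size}(\mu_e).\tag{5}$$
Here each $\nu$ is a known minor or some $\mu_f$ with $f\in T-e$.

We may assume that the minors with $c_\nu\neq0$ are linearly independent. Otherwise, shift the coefficients along a dependency, in a direction that does not increase the cost, until one vanishes. There are then at most $n^2$ such minors. By Cramer's rule and Hadamard's inequality, their coefficients satisfy $2^{-n^2}\le|c_\nu|\le2^{n^2}$.

Now let $\mathbf y$ be any input for which all $\mathcal Q(S_0\cup(T-e))$-terms are stable. We claim that (4) holds at $\mathbf y$ for every minor in (5).

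- A minor on the right side has all five edges in $S_0\cup(T-e)$. By stability, its paths remain thin at $\mathbf y$, up to a factor 2.
- Each entry of $\mu_e$ is live, so it is also the entry of a thin path with all edges in $S_0$. Let $\alpha'$ be the area of that path, and $\alpha$ the area of the corresponding path of $\mu_e$. The value of $h$ at the entry is $(1+O(\theta))\alpha'$ at both inputs. The ratio $\alpha'/\alpha$ is $1+O(\theta)$ at $\mathbf x$, hence also at $\mathbf y$.

Evaluating (5) at $z=\log|h|$ now gives, at both inputs,
$$\Sigma_{\mu_e}=\sum_\nu c_\nu(1+O(\theta))\Sigma_\nu.$$
Solve this equation for the main term of $\mu_e$. No other term involves $h(e)$, so all ratios among the other terms are stable. At $\mathbf x$, their total absolute value, with coefficients, is at most $(8+9n^4)\operatorname{size}(\mu_e)$. By the Dominance Lemma, the main term keeps its sign, and therefore so does $h(e)$. ∎

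Apply the Sampling Lemma to $S_1$ and the targets outside $S_0$. In expectation, only $4DR=O(Z/R)$ targets are not inferred. There are $\Omega(Z)$ targets, so the Main Lemma follows.

**Theorem 5.7.** *All pairs among $n$ points and $n$ lines can be resolved with $O(n^{4/3}/\log^{1/9}n)$ expected comparisons.*

*Proof.* After the preparation in Section 5.1, run $\log^2n$ rounds. In each round, draw $S$ as in the Main Lemma, sketch $\mathcal Q(S)$, and delete the resolved pairs from $E$. Deletions preserve (E1)–(E3). The expected cost of all rounds is $O((K^3Z/R+n)\log^4n)=o(Z)$.

Each round that begins with a hard subset of size $Z$ deletes $\Omega(Z)$ pairs in expectation. So the expected number of such rounds is $O(K^3)$, and a hard subset of size $Z$ outlasts all rounds with probability $O(K^3/\log^2n)$.

Finish with Lemma 5.1. The total expected cost is
$$O\big(Z\log K+K^6Z/\log^2n\big)=O\big(n^{4/3}\log\log n/\log^{1/8}n\big).\qquad∎$$

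## 6 From Decision Trees to Running Time

We first remove the randomness.

**Theorem 6.1.** *Hopcroft's problem has deterministic algebraic decision trees of depth $O(n^{4/3}/\log^{1/9}n)$ for $d=2$, and of depth $O(n^{\sigma-\varepsilon_d/20}\log^3n)$ for constant $d\ge3$.*

*Proof.* Use (1) with $b=n^{1/20}$ to obtain $M=\Theta((n/b)^\sigma)$ subproblems, padding with empty ones if necessary. Let $G(b)$ be the bound of Theorem 4.2 or 5.7. Run the randomized algorithm on each subproblem with independent coins, switching to brute force after $b^2$ comparisons.

By Hoeffding's inequality, for a fixed input the total cost is $O(M\,G(b))$ except with probability $e^{-\Omega(M/b^4)}\le e^{-\Omega(n^{16/15})}$. Inputs with the same sign pattern on $\Gamma$ behave identically, and there are only $n^{O(n)}$ patterns. So one choice of coins works for all inputs. ∎

The last step is the standard precomputation of a decision tree for tiny inputs, as in [17, 5].

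**Theorem 6.2.** *Given $n$ points and $n$ hyperplanes in a constant dimension $d\ge2$, the incident pairs and the point-above-hyperplane pairs can be counted deterministically on the real RAM in time*
$$O\!\left(\frac{n^{4/3}}{(\log\log n)^{1/9}}\right)\ \text{ if } d=2,\qquad O\!\left(\frac{n^{2d/(d+1)}}{\log^{c_d}n}\right)\ \text{ if } d\ge3,$$
*where $c_d>0$ depends only on $d$.*

*Proof.* For inputs of size $b$, the polynomials in $\Gamma$ have rational coefficients with $b^{O(1)}$ bits. Their sign patterns can be listed in $2^{b^{O(1)}}$ time [4]. A minimum-depth tree can then be found by minimax search over all sequences of at most $b^2$ comparisons and answers, again in $2^{b^{O(1)}}$ time. Store the counts at its leaves. For $b=\log^{c'}n$ with a small constant $c'>0$, this takes $O(n)$ time.

Apply (1) twice, reducing the size first to $\log^{10}n$ and then to $b$. Solve each subproblem by walking down the tree, at $O(1)$ time per node. If the tree has depth $G(b)$, the total time is
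$$O\big((n/b)^\sigma\,(G(b)+b\log\log n)+n^\sigma/\log^2n\big).$$
Substituting the bounds of Theorem 6.1 finishes the proof. ∎

**Remark.** Our trees determine the sign of every pair, so a leaf can store a separate count for each point and each hyperplane. Recurrence (1) also holds for such counts [5, §5.2]. Hence $n$ offline halfspace range counting queries on $n$ points can be answered within the same time bounds.

## 7 Final Remarks

One would like a decision tree of near-linear depth, and ultimately an algorithm with exponent below $2d/(d+1)$. We have proved neither. Precomputing trees for inputs of polylogarithmic size can save only polylogarithmic factors in time, so a better exponent would need a different method.

In the plane, even depth $O(n^{4/3-\varepsilon})$ remains open. The bottleneck in our proof is Lemma 5.3, which needs more than $K^8$ scales to force paths to share entries, while only $O(\log n)$ scales exist. This is related to a question in incidence geometry: does every configuration with $n^{4/3-\varepsilon}$ incidences contain a triangle, for some fixed $\varepsilon>0$?

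Our arguments also do not improve the shallow variant of the problem, which governs bichromatic closest pairs and Euclidean minimum spanning trees.
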